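# Two Islands for the Parabolic Anderson Model in Logarithmically Correlated and Independent Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the lattice heat equation with a random potential, started from a point mass. We prove that almost surely, at all large times, its solution is carried by at most two islands. The result covers the two-dimensional discrete Gaussian free field at every coupling. It also covers independent potentials with regular tails ranging from stretched exponential to double exponential. For these the islands are bounded, and they are single sites when the tail is heavier than double exponential. To our knowledge, such an almost sure statement was previously available only for Pareto potentials. For the free field we also identify the scaling limit of the position of the mass and prove aging.

## 1 Introduction

### 1.1 Setup and main results

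Let $\xi$ be a random potential on $\mathbb Z^d$ and let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. The *parabolic Anderson model* is the equation $\partial_tu=\Delta u+\xi u$ with $u(0,\cdot)=\mathbf 1_0$. If $X$ is the walk with generator $\Delta$ started at the origin, its solution is
$$u(t,x)=\mathsf E\Big[e^{\int_0^t\xi(X_s)ds}\,\mathbf 1_{\{X_t=x\}}\Big].$$
We are interested in the normalized mass
$$\pi_t(A):=\frac{\sum_{x\in A}u(t,x)}{\sum_xu(t,x)}.$$
We write $|x|$ for the $\ell^1$ norm and $B(x,R)$ for the closed $\ell^\infty$ ball. Two families of potentials are considered.

**(F)** Here $d=2$ and $\xi=\beta h$ with $\beta>0$. The field $h$ is the discrete Gaussian free field (DGFF) pinned at the origin. Its covariance is $\mathfrak a(x)+\mathfrak a(y)-\mathfrak a(x-y)$, where $\mathfrak a$ is the potential kernel of simple random walk.

**(I)** Here $d\ge1$, the values of $\xi$ are i.i.d., and $\mathbb P(|\xi(0)|>x)\le e^{-x^a}$ for some $a>0$ and all large $x$. On some half-line $[x_0,\infty)$ their law has a positive $C^1$ density $f$, and $\Phi(x):=-\log\mathbb P(\xi(0)>x)$ satisfies there
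$$\Phi'\le C_0\Phi,\qquad |f'|\le C_0\Phi f .$$

Family (I) includes the exponential and Gaussian laws, all Weibull laws $\Phi(x)=x^\kappa$, and all double-exponential laws $\Phi(x)=e^{x/\rho}$.

**Theorem A.** *There are random sites $Z^1_t,Z^2_t$ and constants $C,c>0$ such that the following hold almost surely.*

1. *In case* (F), *$\pi_t\big(B(Z^1_t,(\log t)^C)\cup B(Z^2_t,(\log t)^C)\big)\to1$ as $t\to\infty$.*
2. *In case* (I), *$\liminf_{t\to\infty}\pi_t\big(B(Z^1_t,R)\cup B(Z^2_t,R)\big)\ge1-Ce^{-cR}$ for every $R$.*
3. *In case* (I), *if $\Phi'(x)/\Phi(x)\to0$ as $x\to\infty$, then $\pi_t(\{Z^1_t,Z^2_t\})\to1$.*

For the free field we can also say where the mass is. Set $g=2/\pi$ and $\alpha=\sqrt{2\pi}$. Let $\mathcal Z$ be the critical Liouville measure of the whole-plane Gaussian free field with covariance $-g\log\|x-y\|$. It is defined up to a multiplicative factor. Given $\mathcal Z$, let
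$$\chi\sim\mathrm{PPP}\big(\mathcal Z(dx)\otimes e^{-\alpha v/\beta}dv\big).$$
For $\theta>0$, let $Y(\theta)$ be the position $x$ of the atom $(x,v)\in\chi$ that maximizes $\theta v-|x|$. Multiplying $\mathcal Z$ by a constant shifts all heights equally, so it does not affect $Y$.

**Theorem B.** *In case* (F), *let $Z_t$ be a maximizer of $u(t,\cdot)$ and let $L_t=t/\log\log t$.*

1. *$\pi_t(B(Z_t,R))\to1$ in probability, as $t\to\infty$ followed by $R\to\infty$.*
2. *$(Z_{\theta t}/L_t)_{\theta>0}$ converges to $Y$ in finite-dimensional distributions.*
3. *For each $\theta>0$, $\mathbb P(|Z_{\theta t}-Z_t|\le R)\to\mathbb P(Y(\theta)=Y(1))$, as $t\to\infty$ followed by $R\to\infty$.*

### 1.2 Interpreting the results

#### 1.2.1 Typical and exceptional times

At a typical time a single island carries the mass. However, $\pi_t$ is continuous in $t$, while its location changes by macroscopic jumps. Hence there are arbitrarily late times at which the mass is shared. Theorem A controls these exceptional times: a transition eventually never involves a third island.

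#### 1.2.2 The limiting process

Given $\mathcal Z$, the law of $Y(\theta)$ is proportional to $e^{-\alpha|x|/(\beta\theta)}\mathcal Z(dx)$. The Mecke formula gives the aging function explicitly:
$$\mathbb P(Y(\theta)=Y(1))=\mathbb E\int\frac{\mathcal Z(dx)}{\int\exp\big(-\frac\alpha\beta\min\{|y|-|x|,\,(|y|-|x|)/\theta\}\big)\,\mathcal Z(dy)} .$$
This lies in $(0,1)$ for $\theta\ne1$. The correlations of the potential survive in the limit through $\mathcal Z$, which takes the role that Lebesgue measure has for independent potentials.

### 1.3 Motivation and related work

#### 1.3.1 Intermittency and the number of islands

How many islands carry the solution is a central question about this model; see [K]. Gärtner, König and Molchanov [GKM] showed, for double-exponential and certain heavier tails, that $t^{o(1)}$ islands suffice almost surely. König, Lacoin, Mörters and Sidorova [KLMS] reduced this number to two for Pareto potentials, in their *two cities theorem*.

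For lighter tails, localization on one island was subsequently proved *in probability*. This was done in [LM, ST, FM] for exponential and Weibull potentials, and in [BKS] for double-exponential ones. The almost sure two-island statement is the expected counterpart of these results, and we know of no earlier proof of it in any of these cases. Theorem A provides one. It does not treat tails lighter than double exponential.

Limit processes of the type of $Y$, with Lebesgue measure in place of $\mathcal Z$, appear in [MOS, ST, BKS].

#### 1.3.2 Logarithmically correlated landscapes

Cortines, Gold and Louidor [CGL] analyzed a random walk trapped by the DGFF. They regard a whole cluster of extreme values as one trap and summarize it by one number, its depth. They then discard all but a few traps and read the law of the depths from the extremal process of [BL1]. Aging for that walk is studied in [CLMS].

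We follow the scheme of [CGL], with the principal eigenvalue of a cluster as its depth. The top of the spectrum for Gaussian potentials with decaying correlations is studied in [CLZ]. We are not aware of earlier localization results for the parabolic Anderson model in case (F).

### 1.4 Heuristics and outline

#### 1.4.1 Why three islands do not coexist

The logarithm of the mass on an island is roughly $t$ times its eigenvalue, minus the cost of travelling there. To locate ties directly one would need this random cost with great precision. We avoid computing it.

The logarithm of the total mass is a convex function of the values of $\xi$ at two sites. Its gradient lies in $[0,t]^2$, so the integral of its Hessian determinant is at most $t^2$. If three islands share the mass, this determinant is about $t^4$ for a suitable pair of sites. At a given time this has probability about $t^{-2}$, which is small enough to sum over all times.

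With one site in place of two, this is the familiar convexity argument against coexistence in a random field [AW]. The two-site version plays the part of Minami's estimate [M]. Classifying paths by the best island they visit goes back to [GKM, BKS].

#### 1.4.2 Outline of the paper

Section 2 states the properties of a trapping landscape that we need, and Section 3 verifies them for both families. Section 4 assigns an island to each typical path, and Section 5 rules out three islands. Section 6 finds the limiting landscape of the free field. Section 7 completes the proofs. Two appendices collect spectral estimates and facts about the DGFF.

## 2 From the Lattice to a Finite Set of Traps

Throughout, $T$ is large, $n:=\log T$ and $t\in[T,2T]$. An event is *likely* if its probability is at least $1-C/n^2$. By Borel–Cantelli, almost surely a likely event occurs for all large $T$ of the form $2^j$.

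For a finite set $D$, let $\lambda(D;V)$ be the top eigenvalue of $\Delta+V$ in $D$ with zero boundary values, and put $\lambda(D)=\lambda(D;\xi)$. Let $p^D_\sigma(x,y)$ be the kernel of the semigroup of $\Delta+\xi$ in $D$. The *weight* of a set of paths is the expectation of $e^{\int_0^t\xi(X_s)ds}$ on that set.

### 2.1 Restriction to a box

In both families a union bound gives $A_0\ge1$ such that it is likely that
$$|\xi|\le(\log m)^{A_0}\quad\text{on }B(0,m),\text{ for all }m\ge T.\tag{2.1}$$
In case (F) we take $A_0=2$. Set $\Lambda:=B(0,Tn^{A_0+1})$.

A path that leaves $\Lambda$ makes $m\ge Tn^{A_0+1}$ jumps. Under (2.1), the paths with $m$ jumps have weight at most
$$(2edt/m)^m\,e^{t(\log m)^{A_0}}\le e^{-m/2}.$$
The constant path alone has weight at least $e^{-2T(n^{A_0}+2d)}$, which is far larger. We may therefore discard the paths that leave $\Lambda$, changing $\pi_t$ by $o(1)$ in total variation, uniformly in $t$.

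Let $u_\Lambda(t,x)=p^\Lambda_t(0,x)$ and $U_\Lambda(t)=\sum_xu_\Lambda(t,x)$. Let $Q_t$ be the normalized weight on paths staying in $\Lambda$.

### 2.2 Trap systems

Fix $\delta\in(0,1]$, and let $N=N(T)$ satisfy $n^{A_0+1}\le N\le T^{1/100}$. Under (2.1) we then have $|\xi|\le N$ on $\Lambda$.

A *trap system* consists of a $\sigma$-field $\mathcal G$, a $\mathcal G$-measurable set $\Pi\subset\Lambda$ and a random level $b$, with the following two properties.

**(H1)** It is likely that $0\le b\le N$, that $\lambda(\Lambda\setminus\Pi)\le b-\delta$, and that $U_\Lambda(t)\ge e^{tb}$ for all $t\in[T,2T]$.

**(H2)** There is a likely event in $\mathcal G$ on which $|\Pi|\le N$ and the following holds. For any one or two sites of $\Pi$, the law of $\xi$ at these sites, given $\mathcal G$ and the values of $\xi$ at all other sites, has density at most $N$.

The next proposition is the core of the paper. It is proved in Sections 4 and 5.

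**Proposition 2.1.** *Given a trap system, it is likely that for every $t\in[T,2T]$ there are $Z^1_t,Z^2_t\in\Pi$ with*
$$Q_t\big(X_t\notin B(Z^1_t,N^{14})\cup B(Z^2_t,N^{14})\big)\le2/N .$$

### 2.3 Decay away from the traps

The following deterministic lemma will shrink the two balls.

**Lemma 2.2.** *Fix $\kappa>0$ and define $c_\kappa>0$ by $2d(\cosh c_\kappa-1)=\kappa/4$. Let $T$ be large. Suppose that $U_\Lambda(t)\ge e^{tb'}$ and $\lambda(\Lambda\setminus P)\le b'-\kappa$ for some $b'$ and some $P\subset\Lambda$. Then for $x\in\Lambda\setminus P$,*
$$Q_t(X_t=x)\le e^{-\kappa t}+\frac{4d}{\kappa}\sum_{y\in P}e^{-c_\kappa(|x-y|-1)} .$$

*Proof.* Put $\mu=t^{-1}\log\|u_\Lambda(t)\|_2$. By Cauchy–Schwarz, $\mu\ge b'-\kappa/4$. By the spectral theorem, $s\mapsto\log\|u_\Lambda(s)\|_2$ is convex, and it vanishes at $0$. Hence, for $0\le\sigma\le t$,
$$u_\Lambda(t-\sigma,y)\le e^{\mu(t-\sigma)}\le e^{-\mu\sigma}U_\Lambda(t).$$
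Let $D=\Lambda\setminus P$. Decomposing at the last departure from $P$ gives
$$u_\Lambda(t,x)=p^D_t(0,x)+\sum_{y\in P}\sum_{y'\sim y}\int_0^tu_\Lambda(t-\sigma,y)\,p^D_\sigma(y',x)\,d\sigma .$$
The first term is at most $e^{t(b'-\kappa)}$. Lemma A.1(e) with $\omega=c_\kappa|\cdot-y'|$ gives
$$p^D_\sigma(y',x)\le e^{-c_\kappa|x-y'|+\sigma(b'-3\kappa/4)}.$$
Integrating over $\sigma$ proves the claim. ∎

## 3 The Trapping Landscape: Extremes of the Potential

In both families we round the potential. Put $\eta=n^{-2}$ and $\hat\xi=\eta\lfloor\xi/\eta\rfloor$, and let $\mathcal G=\sigma(\hat\xi)$. The traps are determined from $\hat\xi$, and the remaining randomness supplies (H2).

### 3.1 The free field

**Proposition 3.1.** *In case* (F) *there is a trap system with $\delta=1$ and $N=n^A$, for some constant $A$. It is likely that $0\notin\Pi$.*

We first count the high points. Write $h^*$ for the maximum of $h$ on $B(0,T/n)$. The decomposition $h=h^V+\varphi^V$ is recalled in Appendix B.

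**Lemma 3.2.** *For each deterministic $s=s(T)\ge0$, it is likely that $h^*\ge n$ and*
$$\#\{x\in\Lambda:h_x\ge h^*-s\}\le n^Ce^{\alpha s}.$$

*Proof.* Let $V=B(0,2Tn^3)$. By (B1), it is likely that $\varphi^V$ oscillates by at most $\log n$ on $\Lambda$.

Place $cn^2$ mutually non-adjacent squares of side $T/n^2$ inside $B(0,T/n)$. Their zero-boundary fields are independent. By (B2), each of these fields exceeds $2\sqrt g\,n-C\log n$ somewhere in the central part of its square, with probability at least $1/2$. So it is likely that one of them does.

Choose such a site as a function of these fields. At that site, the difference between $h^V$ and the field of the small square is conditionally a centered Gaussian of variance at most $C\log n$. It is therefore likely that
$$\max_{B(0,T/n)}h^V\ge2\sqrt g\,n-C'\log n .$$
Since $\varphi^V(0)=-h^V_0$ has variance $O(n)$ and $2\sqrt g>1$, it is also likely that $h^*\ge n$.

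Finally, $\operatorname{Var}h^V_x\le gn+C\log n$. Thus for $s'\ge0$,
$$\mathbb P(h^V_x\ge2\sqrt g\,n-s')\le n^CT^{-2}e^{\alpha s'}.$$
Take $s'=s+(C'+1)\log n$, sum over $\Lambda$, and apply Markov's inequality. ∎

*Proof of Proposition 3.1.* Set
$$b=\max_{B(0,T/n)}\hat\xi-5,\qquad\Pi=\{z\in\Lambda:\hat\xi(z)\ge b-2\}.$$
It is likely that $|\xi|\le Cn$ on $\Lambda$ and its outer boundary. By Lemma 3.2 it is likely that $b>2$, so that $0\notin\Pi$, and that $|\Pi|\le n^A$.

We have $\lambda(\Lambda\setminus\Pi)\le b-1$, because $\xi\le b-1$ on this set. Lemma A.1(f), applied to the highest site of $B(0,T/n)$, gives
$$\log U_\Lambda(t)\ge t(b+1)-CT(\log n)/n\ge tb.$$
This proves (H1).

Given all other values, the density of $\xi$ at one or two sites other than $0$ is proportional to $\exp(-\frac1{8\beta^2}\sum_{\text{edges}}(\nabla\xi)^2)$. On the $\mathcal G$-event that $|\hat\xi|\le Cn$ on $\Lambda$ and its outer boundary, the logarithm of this density varies by $O(n\eta)=o(1)$ over the cell specified by $\hat\xi$. The conditional density is then at most $2\eta^{-2}\le N$, provided $A\ge5$. This proves (H2). ∎

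### 3.2 Independent potentials

**Proposition 3.3.** *In case* (I) *there is a trap system with $N=T^{1/100}$, and a constant $r_0$, such that it is likely that*
$$\Pi\cap B(z,\sqrt T)\subset B(z,4r_0)\quad\text{for all }z\in\Pi .\tag{3.1}$$
*Suppose in addition that $\Phi'/\Phi\to0$, and fix $K\ge1$. Then $\Pi^K:=\{x\in\Lambda:\xi(x)\ge b-K\}$ contains $\Pi$, and it is likely that $\Pi^K\cap B(z,\sqrt T)=\{z\}$ for all $z\in\Pi^K$.*

*Proof.* Put $\epsilon=1/(1000d)$. Choose $\delta\le1/3$ with $e^{-6C_0\delta}\ge1-\epsilon$. Then choose $r_0$ so that the error term in Lemma A.1(b) is at most $\delta$. With $B=B(0,r_0)$, define
$$J(v):=\inf\Big\{\sum_{x\in B}\Phi(w_x):w\in\mathbb R^B,\ \lambda(B;w)\ge v\Big\}.$$
This function is finite, nondecreasing and unbounded. For $s\ge0$ it satisfies
$$e^{-J(v)}\le\mathbb P(\lambda(B)\ge v)\le Ce^{-(1-\epsilon)J(v)},\qquad J(v+s)\le e^{C_0s}(J(v)+C).\tag{3.2}$$
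The first inequality holds because $\lambda$ is increasing in the potential. The second is the exponential Chebyshev inequality, since $\Phi(\xi(0))$ is stochastically dominated by a unit exponential plus a constant. The third follows from $\Phi(x+s)\le e^{C_0s}(\Phi(x)+\Phi(x_0))$.

Let $v_T=\sup\{v:J(v)\le(1-\epsilon)dn\}$ and $b=v_T-2\delta$. Note that $b\to\infty$. Call a translate of $B$ *high* if it meets $\Lambda$ and its top eigenvalue for $\hat\xi$ is at least $b-3\delta$. Let $\Pi$ consist of the sites $z\in\Lambda$ that lie in a high ball and have $\hat\xi(z)\ge b-3\delta$.

*Verification of* (H1). Every translate $B'$ of $B$ satisfies $\lambda(B'\cap\Lambda\setminus\Pi)\le b-3\delta+\eta$. Lemma A.1(b) then gives $\lambda(\Lambda\setminus\Pi)\le b-\delta$.

The ball $B(0,T^{1-\epsilon/2})$ contains $cT^{d(1-\epsilon/2)}$ disjoint translates of $B$. By (3.2), each has eigenvalue at least $b+\delta$ with probability at least $T^{-d(1-\epsilon)}$. It is likely that one of them does, and then Lemma A.1(f) gives $U_\Lambda(t)\ge e^{tb}$. Since $U_\Lambda(t)\le e^{tN}$, this also gives $b\le N$.

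*Verification of* (H2) *and* (3.1). By (3.2), $J(b-3\delta)\ge(1-\epsilon)^2dn-C$. So a given ball is high with probability at most $CT^{-d(1-3\epsilon)}$. Hence $\mathbb E|\Pi|\le T^{4d\epsilon}$, and it is likely that $|\Pi|\le N$.

The probability that two disjoint high balls lie within distance $2\sqrt T$ is at most
$$C|\Lambda|\,T^{d/2}\,T^{-2d(1-3\epsilon)}\le T^{-1/4}.$$
This yields (3.1).

It is likely that $\Phi(\hat\xi)\le(d+2)n$ on $\Lambda$. On this $\mathcal G$-event, $\log f$ varies by $O(n\eta)$ over the cell of each site of $\Pi$. The conditional densities in (H2) are therefore at most $2\eta^{-2}\le N$.

*The last assertion.* Taking $w$ very negative except at one site shows that $J(v)\le\Phi(v+2d)$. Hence $\Phi(v_T+\delta+2d)\ge(1-\epsilon)dn$. If $\Phi'/\Phi\to0$, it follows that $\Phi(b-K)\ge(1-2\epsilon)dn$ for large $T$. The same union bound over pairs now applies to $\Pi^K$. ∎

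## 4 From Paths to Islands

Fix a trap system, and work on the likely events of (2.1), (H1) and (H2). Put
$$\gamma=N^{-5},\qquad S=TN^{-3}.$$

The *islands* are the connected components of $\Lambda\cap\bigcup_{z\in\Pi}B(z,N^3)$. They are $\mathcal G$-measurable. There are at most $N$ of them, and each has graph diameter at most $3dN^4$. List them so that $\lambda(I_1)\ge\lambda(I_2)\ge\cdots$, and set
$$P_k=\Pi\cap I_k,\qquad\Lambda_k=\Lambda\setminus(P_1\cup\dots\cup P_{k-1}),\qquad\mu_k=\lambda(\Lambda_k).$$

An index $k$ is *active* if $\lambda(I_k)\ge b-\delta/2$. A path has *class* $k$ if during $[0,t]$ it visits $P_k$ but none of $P_1,\dots,P_{k-1}$. We then write $\tau$ for its first visit to $P_k$. Let $\ell_t(z)$ be the time spent at $z$.

**Proposition 4.1.** *It is likely that for all $t\in[T,2T]$ the following has $Q_t$-probability at least $1-N^{-3}$. The path has an active class $k$, its endpoint is within distance $N^{13}$ of $P_k$, and $\ell_t(z)\ge T/(8N^{15})$ for some $z\in P_k$.*

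### 4.1 Separation of the depths

For $y\in P_k$, let $W_y(\sigma)=\sum_xp^{\Lambda_k}_\sigma(y,x)$.

**Lemma 4.2.** *It is likely that for every active $k$, every $y\in P_k$ and every $\sigma\ge0$,*
$$\lambda(I_k)\le\mu_k\le\lambda(I_k)+CN^{-6},\qquad\mu_{k+1}\le\mu_k-\gamma/2,\tag{4.1}$$
$$e^{-N^5}\le e^{-\sigma\mu_k}W_y(\sigma)\le|\Lambda|^{1/2}.\tag{4.2}$$
*Moreover, $\mu_k\le b-\delta/3$ for the first $k$ that is not active.*

*Proof.* Let $I$ be an active island and $\psi$ its normalized principal eigenfunction. By (H1) and Lemma A.1(c), some $z\in\Pi\cap I$ has $\psi(z)^2\ge c/N$.

Now fix $z\in\Pi$, its island $I$, and another island $I'$. Condition on $\mathcal G$ and on all values other than $\xi(z)$. As a function of $\xi(z)$, the eigenvalue $\lambda(I)$ is convex with derivative $\psi(z)^2$, while $\lambda(I')$ is constant. The set of values of $\xi(z)$ for which
$$\psi(z)^2\ge c/N\quad\text{and}\quad|\lambda(I)-\lambda(I')|\le\gamma$$
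therefore has length at most $2\gamma N/c$.

By (H2) and a union bound over $z$ and $I'$, such a coincidence has probability at most $CN^4\gamma\le C/n^2$. So it is likely that $\lambda(I_{k+1})\le\lambda(I_k)-\gamma$ for every active $k$.

Lemma A.1(b), with $P=\bigcup_{j\ge k}P_j$ and $r=N^3$, gives for every $k$
$$\mu_k\le\max\{\lambda(I_k),\,b-\delta\}+CN^{-6}.$$
Since $I_k\subset\Lambda_k$, this proves (4.1) and the last assertion.

The upper bound in (4.2) is Lemma A.1(a). For the lower bound, let $\psi\ge0$ now be a normalized principal eigenfunction of $\Lambda_k$. By (4.1) and Lemma A.1(c), $\max_{P_k}\psi\ge cN^{-6}$. The eigenvalue equation gives $\psi(x)\ge\psi(x')/(3N)$ for neighbors $x,x'\in\Lambda_k$. Following a path inside $I_k$, we get $\psi\ge e^{-N^5}$ on $P_k$. Finally, $\psi\le1$ implies $W_y(\sigma)\ge e^{\sigma\mu_k}\psi(y)$. ∎

### 4.2 Early arrival

**Lemma 4.3.** *On the event of Lemma 4.2, with $Q_t$-probability at least $1-e^{-\sqrt T}$ the path has an active class and $\tau\le t-S$.*

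*Proof.* Paths without an active class have weight at most $|\Lambda|^{1/2}e^{t(b-\delta/3)}$. This is negligible compared with $U_\Lambda(t)\ge e^{tb}$. The remaining paths to be excluded are of two kinds.

*Paths that linger at a shallower trap.* Fix an active $k$ and a site $w\in\Pi\cap\Lambda_{k+1}$. Consider the class $k$ paths that visit $w$ before $\tau$. Cut each at its first visit to $w$, at its last departure from $w$ before $\tau$, and at $\tau$. By the Markov property, their total weight is
$$\sum_{y\in P_k}\int\nu(d\sigma_1)\;p^{\Lambda_{k+1}}_{\sigma_2}(w,w)\,d\sigma_2\;\nu_y(d\sigma_3)\;W_y(\sigma_4),\tag{4.3}$$
where $\sigma_4=t-\sigma_1-\sigma_2-\sigma_3\ge0$. The positive measures $\nu$ and $\nu_y$ record the weights of the first and third pieces. They do not depend on $\sigma_2$ or $\sigma_4$. The whole expression is at most $U_\Lambda(t)$.

For $\sigma_2\ge S$, Lemma A.1(a) and (4.2) give
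$$p^{\Lambda_{k+1}}_{\sigma_2}(w,w)\,W_y(\sigma_4)\le|\Lambda|^{1/2}e^{N^5-S(\mu_k-\mu_{k+1})}\,p^{\Lambda_{k+1}}_{\sigma_2-S}(w,w)\,W_y(\sigma_4+S).$$
Substitute $\sigma_2-S$ for $\sigma_2$. The part of (4.3) with $\sigma_2\ge S$ is then at most $|\Lambda|^{1/2}e^{N^5-S\gamma/2}U_\Lambda(t)$. As $S\gamma\ge T^{0.9}$, this remains negligible after summing over $k$ and $w$.

*Paths that do not linger and arrive late.* Suppose now that $\tau>t-S$, and that before $\tau$ no site of $\Pi$ is visited at two times $S$ or more apart. Cut $[0,t]$ into blocks of length $S$, the last one possibly shorter. There are at most $2N^3+1$ blocks, and the path visits $\Pi$ in at most $2N+2$ of them.

On the other blocks the semigroup grows at rate at most $b-\delta$. On any block it grows at rate at most $N$. Summing over the choices of blocks bounds the weight by
$$2^{2N^3+1}|\Lambda|^{1/2}\exp\big(t(b-\delta)+3N(2N+2)S\big)\le e^{tb-\delta T/2}.$$
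This is negligible as well. ∎

### 4.3 Behavior after arrival

*Proof of Proposition 4.1.* Condition on an active class $k$ and on the path up to a time $\tau\le t-S$. The rest of the path starts at some $y\in P_k$ and has duration $\sigma\ge S$. Its law is the weight on paths in $\Lambda_k$, divided by $W_y(\sigma)$.

Let $s=N^{11}$. By (4.1) and (4.2), the conditional probability of avoiding $P_k$ during the last $s$ units of time is at most
$$|\Lambda|^{1/2}e^{N^5-s\gamma/2}.$$
Since $|\xi|\le N$, the $Q_t$-probability of making $N^{13}$ or more jumps in $[t-s,t]$ is at most
$$e^{(2N+2d)s}\,\mathbb P(\mathrm{Poisson}(2ds)\ge N^{13}).$$
Both bounds are smaller than $e^{-N}$. This locates the endpoint.

Next, lower the potential on $P_k$ by $N^6$. By (4.1) and Lemma A.1(d), the top eigenvalue in $\Lambda_k$ becomes at most $\mu_k-\gamma/4$. So the conditional probability of spending time at most $x$ in $P_k$ is at most
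$$e^{N^6x}\,|\Lambda|^{1/2}e^{N^5-S\gamma/4}.$$
This is negligible for $x=S\gamma/(8N^6)=T/(8N^{14})$. As $|P_k|\le N$, some site of $P_k$ receives time at least $x/N$. ∎

## 5 Coexistence of Islands

**Proposition 5.1.** *It is likely that at every $t\in[T,2T]$, at most two classes have $Q_t$-probability $N^{-2}$ or more.*

For distinct $z_1,z_2\in\Pi$, let $\mathcal D_t(z_1,z_2)$ be the determinant of the covariance matrix of $(\ell_t(z_1),\ell_t(z_2))$ under $Q_t$. Let $\mathbb T=[T,2T]\cap(T+N^{-1}\mathbb Z)$.

**Lemma 5.2.** *It is likely that $\mathcal D_t(z_1,z_2)<T^4N^{-77}$ for all $t\in\mathbb T$ and all distinct $z_1,z_2\in\Pi$.*

*Proof.* Fix $t,z_1,z_2$. Condition on $\mathcal G$ and on the potential at all other sites. Regard $F=\log U_\Lambda(t)$ as a function of $(\xi(z_1),\xi(z_2))\in\mathbb R^2$.

This function is smooth. Its gradient is the $Q_t$-mean of $(\ell_t(z_1),\ell_t(z_2))$, which lies in $[0,t]^2$. Its Hessian is the covariance matrix, so $F$ is convex and $\det\nabla^2F=\mathcal D_t$.

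If $\nabla F$ takes the same value at two distinct points, then $F$ is affine between them, and the Hessian is singular at both. Thus $\nabla F$ is injective on $\{\det\nabla^2F>0\}$. The change of variables formula gives
$$\int_{\mathbb R^2}\det\nabla^2F\le t^2\le4T^2 .$$
By (H2) and Markov's inequality, the stated bound fails with conditional probability at most $4N^{78}T^{-2}$. There are at most $N^2$ pairs and $TN+1$ times. The total is at most $CN^{81}/T\le CT^{-0.19}$. ∎

*Proof of Proposition 5.1.* Work on the events of Proposition 4.1 and Lemma 5.2. Suppose that classes $k_1<k_2<k_3$ each have $Q_t$-probability at least $N^{-2}$.

By Proposition 4.1 and the pigeonhole principle, for $i=1,2$ there is $z_i\in P_{k_i}$ with
$$Q_t\big(\text{class }k_i,\ \ell_t(z_i)\ge T/(8N^{15})\big)\ge N^{-3}/2 .$$
Let $t'\in\mathbb T$ satisfy $t-1/N<t'\le t$. Since $|\xi|\le N$, every event determined by the path up to time $t'$ has $Q_t$-probability at most $e^3$ times its $Q_{t'}$-probability.

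Put $x=TN^{-16}$ and $\ell=(\ell_{t'}(z_1),\ell_{t'}(z_2))$. A path of class $k$ avoids $P_j$ for all $j<k$. Hence each of the three events
$$\{\ell_1\ge x\},\qquad\{\ell_1=0,\ \ell_2\ge x\},\qquad\{\ell_1=\ell_2=0\}$$
has $Q_{t'}$-probability at least $N^{-4}$.

For three independent copies $\ell^{(1)},\ell^{(2)},\ell^{(3)}$ of $\ell$, expanding the determinant gives
$$\mathcal D_{t'}(z_1,z_2)=\tfrac16\,E\big[\det(\ell^{(1)}-\ell^{(3)},\,\ell^{(2)}-\ell^{(3)})^2\big].$$
When the copies lie in the three events respectively, the determinant has modulus at least $x^2$. Therefore
$$\mathcal D_{t'}(z_1,z_2)\ge\tfrac16N^{-12}x^4\ge T^4N^{-77},$$
which contradicts Lemma 5.2. ∎

*Proof of Proposition 2.1.* Take $Z^1_t$ and $Z^2_t$ in the sets $P_k$ of the two most probable classes, or equal if there is only one class. By Proposition 5.1, the other classes have total probability at most $1/N$. Now apply Proposition 4.1 and the bound on the diameter of an island. ∎

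## 6 The Limiting Landscape of the Free Field

In this section we are in case (F), and $L=T/\log n$. A site $x$ is a *peak* if it maximizes $h$ on $B(x,\sqrt T)$. Its *depth* is $\lambda_x:=\lambda(B(x,\sqrt T))$.

For fixed $K\ge2$, let $V=B(0,2KL)$ and $a_T=\beta(m_L+\varphi^V(0))$, with $m_L$ as in Appendix B.

### 6.1 Law asymptotics for the depths

**Proposition 6.1.**

*(a) Fix $A$. With probability tending to one as $T\to\infty$ followed by $r\to\infty$, every site of $B(0,KL)$ with $\xi\ge a_T-A$ is within distance $r$ of a peak. Moreover, any two such sites are either within distance $r$ or at least $L/r$ apart.*

*(b) The points $(x/L,\lambda_x-a_T)$, over the peaks $x\in B(0,KL)$, converge in law to the restriction of $\chi$ to $[-K,K]^2\times\mathbb R$, up to a common shift of heights. The largest height is tight.*

*(c) For every $\epsilon>0$ there is $A$ such that for large $T$, with probability at least $1-\epsilon$,*
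$$\max_{B(0,2^iL)}h\le\max_{B(0,L)}h+A(i+1)\qquad\text{for all }0\le i\le10\log n .$$

*Proof.* Part (a) follows from (B3), because the oscillation of $\varphi^V$ is tight by (B1).

For (b) we use the mapping argument of [CGL, Section 3.4]. Since $\xi(x)-4\le\lambda_x\le\xi(x)$ at a peak, only peaks above a fixed level $a_T-A$ matter. Apply (a) at the level $a_T-A-5$, and then Lemma A.1(b) with $P=B(x,r)$. This shows that
$$\lambda_x=\lambda(B(x,2r))+O(r^{-2})$$
for all such peaks, with high probability. On these balls $\varphi^V$ is constant up to $o(1)$.

Each such cluster contains exactly one local maximum of $h^V$. Let $v$ be its centered height and $\omega$ its shape, as in (B2). Up to errors that vanish as $T\to\infty$ followed by $r\to\infty$,
$$\lambda_x-a_T=\beta v+\beta\big(\varphi^V(x)-\varphi^V(0)\big)+\lambda(B(0,2r);-\beta\omega).$$
The last term is continuous in $\omega$. As $r\to\infty$ it increases to a limit $\lambda(\omega)\in[-4,0]$.

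By (B1), (B2) and the Poisson mapping theorem, the limit is a Cox process with intensity
$$\frac1\beta\Big(\int e^{\alpha\lambda(\omega)/\beta}\nu(d\omega)\Big)\,e^{\alpha\Theta(x)}Z^D(dx)\otimes e^{-\alpha v/\beta}dv .$$
Here $D=(-2K,2K)^2$, and $\Theta$ is the harmonic part of the whole-plane field in $D$, independent of $Z^D$. By the Markov property of that field, $e^{\alpha\Theta}Z^D$ is distributed as the restriction of $\mathcal Z$ to $D$, up to a multiplicative factor. This proves (b).

For (c), let $V_i=B(0,2^{i+1}L)$. We use three bounds:

- The variable $\varphi^{V_i}(0)-\varphi^{V_0}(0)$ is a centered Gaussian of variance at most $Ci$.
- The oscillation of $\varphi^{V_i}$ on $B(0,2^iL)$ has Gaussian tails, by (B1).
- By (B3), $\max h^{V_i}\le m_L+A'(i+1)$ except with probability $Ce^{-cA'(i+1)}$, when $A'$ is large.

Sum the failure probabilities over $i$. To conclude, note that $\max_{B(0,L)}h-m_L-\varphi^{V_0}(0)$ is tight, by (B1) and (B2). ∎

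### 6.2 The cost of travel

Fix $\theta>0$ and put $t=\theta T$. We use the trap system of Proposition 3.1 and the classes of Section 4, with $t$ in the role of $T$.

**Lemma 6.2.** *Fix $\epsilon\in(0,1/4)$. With probability tending to one, for all active $k$ and all $y\in P_k$, the paths of class $k$ have weight at most*
$$\exp\big(t\lambda(I_k)-(1-2\epsilon)|y|\log n+o(T)\big),$$
*where the error is uniform in $k$ and $y$.*

*Proof.* Call a site of $\Lambda$ *elevated* if $\xi\ge b-n^{1-\epsilon}$ there. By Lemma 3.2, there are only $T^{o(1)}$ elevated sites.

Define $\omega(x)=w(|x|)$ with $w(0)=0$, as follows. The increment $w(j+1)-w(j)$ is $0$ if some elevated site has norm $j$ or $j+1$. Otherwise it is $(1-2\epsilon)\log n$. Then
$$\omega(x)\ge(1-2\epsilon)(|x|-T^{o(1)})\log n .$$

The function $\zeta$ of Lemma A.1(e) vanishes at elevated sites, and it is at most $4n^{1-2\epsilon}$ elsewhere. At the other sites we thus have $\xi+\zeta\le b-n^{1-\epsilon}/2$. Lemma A.1(d) gives $\lambda(\Lambda_k;\xi+\zeta)\le\mu_k+o(1)$. Hence
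$$p^{\Lambda_k}_\sigma(0,x)\le e^{-\omega(x)+\sigma(\mu_k+o(1))}.$$

Cut a class $k$ path at $\tau$. Bound the first piece by this estimate at a neighbor of $P_k$, and the second piece by (4.2). Summing over the neighbors and integrating over $\tau$ costs a factor polynomial in $T$. The claim follows from (4.1) and the bound on the diameter of $I_k$. ∎

## 7 Conclusion of the Proofs

### 7.1 Proof of Theorem A

Apply Proposition 2.1 along $T=2^j$ and use Borel–Cantelli. In case (F), Proposition 3.1 makes $N^{14}$ a power of $\log T$. This proves part 1.

In case (I) we have $N^{14}=T^{0.14}$. Let $Z\in\{Z^1_t,Z^2_t\}$ and apply Lemma 2.2 with $P=\Pi$, $b'=b$ and $\kappa=\delta$.

By (3.1), the sites of $\Pi$ outside $B(Z,4r_0)$ are at distance at least $\sqrt T/2$ from $B(Z,N^{14})$. Their contribution to the mass of that ball is $o(1)$. The remaining sites are bounded in number. So for $R\ge4r_0$,
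$$Q_t\big(X_t\in B(Z,N^{14})\setminus B(Z,R)\big)\le Ce^{-cR}+o(1).$$
This proves part 2.

If $\Phi'/\Phi\to0$, apply Lemma 2.2 with $P=\Pi^K$ and $\kappa=K$ instead. The only site of $\Pi^K$ in $B(Z,\sqrt T)$ is $Z$ itself, and $c_K\ge c_1$. Hence
$$Q_t\big(X_t\in B(Z,N^{14})\setminus\{Z\}\big)\le C/K+o(1).$$
The sites $Z^1_t,Z^2_t$ do not depend on $K$. Letting $K\to\infty$ along the integers proves part 3. ∎

### 7.2 Proof of Theorem B

Fix $\theta$ and put $t=\theta T$. Each statement below holds with probability arbitrarily close to one for large $T$, once the constants are chosen in the order in which they appear.

*The optimal peak.* Set $\Psi(x)=\theta\lambda_x-|x|/L$, and let $x_\theta$ maximize $\Psi$ over the peaks in $B(0,KL)$. Write $M=\max_{B(0,L)}\xi$. By Proposition 6.1(a),
$$\Psi(x_\theta)\ge\theta(M-4)-3 .$$
By Proposition 6.1(c), we may take $K$ so large that
$$\theta\lambda(I)-\frac{|y|}{2L}\le\theta(M-4)-4\tag{7.1}$$
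whenever $y\in\Lambda\setminus B(0,KL/2)$ and $I\subset B(y,\sqrt T)$.

In particular $x_\theta\in B(0,KL/2)$, and $x_\theta$ does not change if $K$ is increased. Passing to the limit in Proposition 6.1(b) shows that $Y(\theta)$ exists. It also shows that $Y(\theta)$ agrees with the maximizer over $[-K,K]^2$, with probability close to one.

The limiting heights have a continuous law, so the maximizer is unique. Thus every other peak in $B(0,KL)$ has $\Psi\le\Psi(x_\theta)-c'$ for some $c'>0$. Furthermore, $x_\theta/L$ converges in law to $Y(\theta)$, jointly for finitely many values of $\theta$.

*The optimal peak carries the mass.* Since $|\xi|\le Cn$ on $\Lambda$, Lemma A.1(f) gives
$$\log U_\Lambda(t)\ge T\big(\Psi(x_\theta)-o(1)\big).\tag{7.2}$$
Apply Lemma 6.2 with $\epsilon<1/4$ so small that $3\epsilon K<c'/2$. There are three kinds of active class $k$.

- If $P_k$ has a site outside $B(0,KL/2)$, the class is negligible by (7.1) and (7.2).
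- If $\xi<a_T-A$ on $I_k$, with $A$ large, the class is negligible because $M-a_T$ is tight.
- Otherwise, Proposition 6.1(a) gives a peak $x$ within distance $r$ of $I_k$. Then $I_k\subset B(x,\sqrt T)$, so $\lambda(I_k)\le\lambda_x$. The class has weight at most $\exp(T(\Psi(x)+3\epsilon K+o(1)))$, which is negligible unless $x=x_\theta$.

By Proposition 4.1, all but $o(1)$ of the mass therefore lies in $B(x_\theta,n^C)$.

*The island is bounded.* Apply Lemma 2.2 with
$$b'=t^{-1}\log U_\Lambda(t),\qquad\kappa=1,\qquad P=\{x\in\Lambda:\xi(x)\ge b'-1\}.$$
By (7.2), $b'\ge a_T-A$ for large $A$. Proposition 6.1(a) then gives $P\cap B(x_\theta,\sqrt T)\subset B(x_\theta,r)$ for large $r$. As in Section 7.1, it follows that
$$\pi_t(B(x_\theta,R))\to1$$
in probability, as $T\to\infty$ followed by $R\to\infty$.

Consequently $|Z_{\theta T}-x_\theta|$ is tight, which proves parts 1 and 2. Distinct peaks are at least $\sqrt T$ apart, and distinct atoms of $\chi$ have distinct positions. Proposition 6.1(b) therefore gives $\mathbb P(x_\theta=x_1)\to\mathbb P(Y(\theta)=Y(1))$, up to an error that vanishes as $K\to\infty$. This proves part 3. ∎

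## Appendix A Spectral Estimates

These estimates are standard in nature. Part (b) is the usual localization formula, and part (e) is the Combes–Thomas and Agmon method.

**Lemma A.1.** *Let $D$ be finite and let $P\subset\mathbb Z^d$. Write $B(P,r)=\bigcup_{z\in P}B(z,r)$.*

*(a) We have $\max_D\xi-2d\le\lambda(D)\le\max_D\xi$ and $\sum_xp^D_\sigma(y,x)\le|D|^{1/2}e^{\sigma\lambda(D)}$. For $0\le s\le\sigma$,*
$$p^D_\sigma(w,w)\le e^{s\lambda(D)}p^D_{\sigma-s}(w,w).$$

*(b) For $r\ge1$,*
$$\lambda(D)\le\max\{\lambda(D\cap B(P,r)),\lambda(D\setminus P)\}+Cr^{-2},\qquad\lambda(D)\le\sup_x\lambda(D\cap B(x,r))+Cr^{-2}.$$

*(c) If $\lambda(D\setminus P)\le\lambda(D)-\kappa$ with $\kappa>0$, then a normalized principal eigenfunction $\psi$ of $D$ satisfies $\sum_P\psi^2\ge(1+4d^2/\kappa^2)^{-1}$.*

*(d) If $\lambda(D\setminus P)\le\mu$, and $\xi\le\mu-\kappa$ on $P$ with $\kappa>0$, then $\lambda(D)\le\mu+4d^2/\kappa$.*

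*(e) For any real function $\omega$, put $\zeta(x)=\sum_{y\sim x}(\cosh(\omega(x)-\omega(y))-1)$. Then*
$$p^D_\sigma(x,y)\le\exp\big(\omega(x)-\omega(y)+\sigma\lambda(D;\xi+\zeta)\big).$$

*(f) Suppose that $|\xi|\le M$ on $\Lambda$, with $M\ge2d$. If $D\subset\Lambda$ and $|y|\le m\le Mt$ for all $y\in D$, then $U_\Lambda(t)\ge e^{t\lambda(D)}(e^3M)^{-m}$.*

*Proof.* Write $H=\Delta+\xi$. Part (a) follows from the variational principle and the spectral theorem.

(b) If $\sum_i\phi_i^2=1$, then
$$\sum_i\langle\phi_if,H\phi_if\rangle=\langle f,Hf\rangle-\sum_{\{x,y\}:\,x\sim y}f(x)f(y)\sum_i(\phi_i(x)-\phi_i(y))^2 .$$
For the first inequality, use the cosine and sine of $\frac\pi2\min\{\operatorname{dist}_\infty(\cdot,P)/r,1\}$. For the second, use all translates of the $\ell^2$-normalized function $(r-\|x\|_\infty)_+$. In both cases the inner sum is $O(r^{-2})$.

(c) Split $\psi=\psi_1+\psi_2$ into its parts on and off $P$. On $D\setminus P$, the function $(\lambda(D)-H)\psi_2$ equals the adjacency operator applied to $\psi_1$. Hence $\kappa\|\psi_2\|\le2d\|\psi_1\|$.

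(d) With the same splitting,
$$\langle f,Hf\rangle\le(\mu-\kappa)\|f_1\|^2+\mu\|f_2\|^2+4d\|f_1\|\|f_2\|\le(\mu+4d^2/\kappa)\|f\|^2 .$$

(e) The symmetric part of $e^\omega He^{-\omega}$ has off-diagonal entries $\cosh(\omega(x)-\omega(y))$. As a quadratic form it is at most $H+\zeta$. So the semigroup of $e^\omega He^{-\omega}$ has norm at most $e^{\sigma\lambda(D;\xi+\zeta)}$.

(f) Let $y$ maximize a nonnegative principal eigenfunction of $D$. Then $\sum_xp^D_s(y,x)\ge e^{s\lambda(D)}$ for all $s$. Put $j=|y|$ and $\sigma=j/M$. A single shortest path gives
$$p^\Lambda_\sigma(0,y)\ge e^{-(M+2d)\sigma}\sigma^j/j!\ge(e^2M)^{-j}.$$
Multiply by $e^{(t-\sigma)\lambda(D)}\ge e^{t\lambda(D)-j}$. ∎

## Appendix B The Free Field in Two Dimensions

For a square $V$, let $\varphi^V$ be the harmonic extension to $V$ of the values of $h$ outside it, and put $h^V=h-\varphi^V$. By the Gibbs–Markov property, $h^V$ is a zero-boundary DGFF, independent of the increments of $\varphi^V$. The fields of non-adjacent squares are independent. If $V$ has side $R$, then $\operatorname{Var}h^V_x\le g\log R+C$, and $\operatorname{Var}h^V_x=g\log R+O(1)$ in the central part of $V$. Set
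$$m_R=2\sqrt g\log R-\tfrac34\sqrt g\log\log R.$$

**(B1)** For $V=B(0,2R)$, the oscillation of $\varphi^V$ on $B(0,3R/2)$ has Gaussian tails, uniformly in $R$. The field $\varphi^V(R\,\cdot)-\varphi^V(0)$ converges in law, uniformly on $[-\frac32,\frac32]^2$, to the harmonic part of the whole-plane field.

To see this, let $\varpi$ be the harmonic measure of $V$. Then
$$\operatorname{Var}(\varphi^V_x-\varphi^V_y)=\sum_z(\varpi(x,z)-\varpi(y,z))\big(\mathfrak a(z-y)-\mathfrak a(z-x)\big)\le C|x-y|/R .$$
The tail bound and tightness follow from the inequalities of Dudley and Borell. The covariances converge by the invariance principle and the expansion $\mathfrak a(x)=g\log\|x\|+c_0+O(\|x\|^{-2})$.

**(B2)** [BL1, Theorem 2.1]. Let $V$ approximate $RD$ for a square $D$, and let $r_R\to\infty$ with $r_R/R\to0$. For each $r_R$-local maximum $x$ of $h^V$, record its position $x/R$, its height $v=h^V_x-m_R$ and its shape $\omega=h^V_x-h^V_{x+\cdot}$. The resulting point process converges in law to
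$$\mathrm{PPP}\big(Z^D(dx)\otimes e^{-\alpha v}dv\otimes\nu(d\omega)\big).$$
Here $\nu$ is a probability measure on $[0,\infty)^{\mathbb Z^2}$ with $\omega_0=0$. The random measure $Z^D$ is finite, has full support, has no atoms and charges no fixed line. It is a constant multiple of the critical Liouville measure of the zero-boundary field in $D$; see [BL2], in particular Theorem 2.9, and [BGL].

**(B3)** [DZ]. Let $V$ be a square of side $R$. For $1\le s\le\sqrt{\log R}$,
$$\mathbb P(\max h^V>m_R+s)\le Cse^{-\alpha s}.$$
For fixed $A$, the probability that two sites with $h^V\ge m_R-A$ are at a distance between $r$ and $R/r$ tends to zero, as $R\to\infty$ followed by $r\to\infty$.
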